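\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\title{Co-soficity is undecidable for a metabelian group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{nta}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\sub}{sub}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\enc}{enc}
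\DeclareMathOperator{\dec}{dec}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\maketitle

\begin{abstract}
We give an explicit finitely generated metabelian group whose invariant random subgroups encode rational points. Every compact real algebraic set defined over $\Q$ embeds into the space of its invariant random subgroups so that the co-sofic points are exactly the limits of rational points. Moreover, Hilbert's tenth problem over $\Q$ reduces, with an absolute gap, to estimating the local statistics of the finite actions of this one group. By the recent negative solution of that problem, no algorithm can make such estimates. Parallel results hold for finite-dimensional unitary representations.
\end{abstract}

\section{Introduction}

The permutation stability of an amenable group depends on which of its invariant random subgroups are co-sofic. We show that, already for one metabelian group, the co-sofic ones admit no effective description.

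\begin{dfn}
Let $G$ be a countable group and $\Sub(G)\subset 2^G$ the compact space of its subgroups. An \textit{invariant random subgroup} (\textit{IRS}) is a conjugation-invariant Borel probability measure on $\Sub(G)$. It has \textit{finite index} if it is concentrated on finite index subgroups. It is \textit{co-sofic} if it lies in the weak* closure of the finite index IRSs.
\end{dfn}

\begin{dfn}
A \textit{test} for $G$ is a clopen set $T\subset\Sub(G)$, presented as a Boolean combination of finitely many conditions ``$g\in H$''. Its \textit{sofic value} $\val(T)$ is the supremum of $\mu(T)$ over the finite index IRSs $\mu$. Equivalently, it is the supremum, over finite $G$-sets, of the proportion of points whose stabilizer lies in $T$.
\end{dfn}

Let $X$ be the set of lines in $\Z^3$ parallel to one of the vectors $(1,0,0)$, $(0,1,0)$, $(0,0,1)$, $(1,1,1)$. Fix a non-trivial finitely generated abelian group $A$, for instance $\Z/2\Z$. From now on
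\[
G=\Z^3\ltimes\bigoplus_X A,
\]
where $\Z^3$ translates the lines. This group is finitely generated and metabelian. The main result is as follows.

\begin{thm}\label{main}
There are a constant $\delta>0$ and an algorithm which assigns a test $T_P$ for $G$ to each non-constant polynomial $P$ with integer coefficients, in any number of variables, so that the following hold.
\begin{enumerate}
\item Some IRS $\mu$ of $G$ satisfies $\mu(T_P)=1$.
\item If $P$ has a rational zero, then some finite index IRS $\mu$ satisfies $\mu(T_P)=1$.
\item If $P$ has no rational zero, then $\val(T_P)\leq 1-\delta$.
\end{enumerate}
\end{thm}

It is proved in the preprint \cite{O26} that no algorithm decides whether a polynomial with integer coefficients has a rational zero. We use that result only for the next corollary.

\begin{cor}\label{undec}
No algorithm distinguishes the tests for $G$ of sofic value $1$ from those of sofic value at most $1-\delta$. For every $\varepsilon\in(0,1)$, there is a finitely generated metabelian group for which no algorithm distinguishes sofic value $1$ from sofic value at most $\varepsilon$.
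\end{cor}

The construction also reproduces the position of the rational points among the real points of a variety.

\begin{thm}\label{univ}
Let $V$ be an affine variety over $\Q$ with $V(\R)$ compact. There is a continuous injection $t\mapsto\mu_t$ from $V(\R)$ to the space of IRSs of $G$ such that $\mu_t$ is co-sofic if and only if $t$ lies in the closure of $V(\Q)$.
\end{thm}

There is a unitary counterpart. A \textit{trace} on $G$ is a positive definite class function $\varphi$ with $\varphi(1)=1$, and $\tr$ denotes the normalized trace of matrices.

\begin{thm}\label{unitary}
Let $A=\Z/2\Z$.
\begin{enumerate}
\item From $P$ one can compute a projection $p\in\Q[G]$ with the following property. If $P$ has a rational zero, then $\rho(p)=1$ for some finite-dimensional unitary representation $\rho$ of $G$. Otherwise $\tr\rho(p)\leq1-\delta$ for every such $\rho$.
\item For $V$ as in Theorem \ref{univ}, there is a continuous injection $t\mapsto\varphi_t$ from $V(\R)$ to the traces on $G$ such that $\varphi_t$ is a pointwise limit of traces of the form $\tr\circ\rho$ if and only if $t$ lies in the closure of $V(\Q)$.
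\end{enumerate}
\end{thm}

We recall the background. A group is \textit{permutation stable} (\textit{P-stable}) if every sequence of maps to symmetric groups that is asymptotically multiplicative in the normalized Hamming metric is asymptotically close to a sequence of homomorphisms. Becker, Lubotzky and Thom found the link with IRSs.

\begin{thm}[{\cite[Theorem 1.3]{BLT19}}]\label{blt}
A finitely generated amenable group is P-stable exactly when all of its IRSs are co-sofic.
\end{thm}

They deduced that virtually polycyclic groups are P-stable. Levit and Lubotzky \cite{LL22} treated the lamplighter groups and asked about all finitely generated metabelian groups. Ishikura \cite{I23} proved that free metabelian groups are P-stable, and pointed to the difficulty of recognizing co-sofic IRSs of solvable groups. For Hilbert--Schmidt stability of amenable groups, the corresponding criterion is that every trace be a limit of finite-dimensional ones \cite{HS18}. The metabelian case is studied in \cite{LV24,Y25}. Recent quantitative work includes \cite{B26,DV26}.

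Tests and sofic values were introduced, in a slightly more general form, by Bowen, Chapman, Lubotzky and Vidick \cite{BCLV24}. Bowen, Chapman and Vidick \cite{BCV25} proved that sofic values cannot be approximated for free groups, which refuted the Aldous--Lyons conjecture. Their proof adapts that of $\mathrm{MIP}^*=\mathrm{RE}$ \cite{JNVWY20}. Corollary \ref{undec} reaches the same conclusion for a single amenable group. Moreover, this group is residually finite and belongs to a class in which the classical decision problems for elements are solvable \cite{BCR94}.

\begin{rmk}
The situation is the opposite for a finitely generated free metabelian group. Listing its finite actions gives lower bounds converging to $\val(T)$. As in \cite{BCLV24}, linear programs on larger and larger balls give upper bounds converging to the maximum of $\mu(T)$ over all IRSs. The two limits agree by \cite{I23} and Theorem \ref{blt}, so the sofic value is computable.
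\end{rmk}

\begin{rmk}
Take $V=\{2t^2=1\}$ in Theorems \ref{univ} and \ref{unitary}. It follows that $G$ is not P-stable, and that for $A=\Z/2\Z$ it is not Hilbert--Schmidt stable either. So the questions in \cite[Section 1.5]{LL22} and \cite[Question 5]{LV24} have negative answers.

This conflicts with \cite[Theorem 1.4]{LL22}, which asserts P-stability of $Q\ltimes\bigoplus_XA$ for all finitely generated abelian $Q$ and $A$ and all $Q$-sets $X$ with finitely many orbits. That statement cannot hold in this generality. Our $X$ has four orbits with different stabilizers. The lines meeting a box of side $L$ are far from distinct modulo $L\Z^3$, so data on them cannot simply be repeated periodically. Our results say nothing against the case of one orbit, or against \cite{I23}, which does not use that theorem.
\end{rmk}

\begin{rmk}
The undecidability above concerns the IRSs of a fixed group. We do not know whether P-stability of a given metabelian group is decidable. The group $G$ is not finitely presented, and we do not know a finitely presented metabelian example.
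\end{rmk}

The proof works with colorings of $X$. A real number $\alpha$ is stored as the frequency of a function $a\mapsto\alpha a \bmod 1$. A product is stored in the function $(a,b)\mapsto\lfloor\alpha a\rfloor\beta b \bmod 1$, whose increment in $b$ is within $|\beta|$ of $\alpha\beta a$. Colors of lines are exactly invariant in one direction, so a local rule can check identities between far-away values of these functions. We show that approximate validity of the rule at most points forces \emph{exact} equations between the frequencies. The frequencies of a periodic coloring are rational.

Several ingredients have well-known origins. Lemma \ref{blr} is the linearity test of \cite{BLR93}, with the Fourier proof of \cite{BCHKS96}. The bracket function comes from the Heisenberg nilmanifold \cite{BL07}. Proposition \ref{flux} uses the commutator pairing of a $2$-cocycle; for related rigidity and related equations see \cite{ET12,A13}. The splitting of equations into sums and products is the usual first step in universality theorems such as \cite{M88}.

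\textbf{Organization of the paper.} Section \ref{cols} relates IRSs of $G$ to colorings. Section \ref{adds} proves the rigidity statements for almost additive functions. In Section \ref{rules} we attach a local rule to a system of equations and analyze it. Theorems \ref{main} and \ref{univ} and Corollary \ref{undec} are proved in Section \ref{proofs}, and Theorem \ref{unitary} in Section \ref{units}.

\section{Colorings of lines}\label{cols}

\subsection{Periodic colorings}

Set $Q=\Z^3$. We write its elements as $n=(a,b,c)$ and also regard $a,b,c$ as linear forms on $\R^3$. Consider the set
\[
\Pi=\{(a,b),\ (b,c),\ (a+b,c),\ (a,b+c)\}
\]
of surjections $Q\to\Z^2$. Their kernels are generated by $(0,0,1)$, $(1,0,0)$, $(1,-1,0)$ and $(0,1,-1)$. Any three of these vectors form a basis, and the fourth is their sum up to signs. After a change of basis we may therefore identify $X$ with the set of fibers of the maps in $\Pi$. Each form in
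\[
\mathcal L=\{a,\ b,\ c,\ a+b,\ b+c\}
\]
factors through exactly two members of $\Pi$.

\begin{nta}
A function on $\Z^d$ is \textit{periodic} if it is invariant under a finite index subgroup. We write $\E$ for its mean over a period. Densities of periodic sets are defined in the same way.
\end{nta}

\begin{dfn}
Let $\Sigma$ be a finite set. A \textit{coloring} is an element $\omega\in\Sigma^X$. Equivalently, it is a family $(\omega^\pi)_{\pi\in\Pi}$ of functions $Q\to\Sigma$ such that $\omega^\pi$ factors through $\pi$. The group $Q$ acts by $(n\omega)^\pi(n')=\omega^\pi(n+n')$.

A \textit{rule} is a clopen set $C\subset\Sigma^X$. If $\omega$ is periodic, $d(\omega,C)$ denotes the density of $\{n\mid n\omega\in C\}$. A \textit{periodic measure} is a finitely supported invariant probability measure on $\Sigma^X$. We write $\Per(\Sigma)$ for the weak* closure of the set of periodic measures.
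\end{dfn}

For $\nu\in\Per(\Sigma)$ and a rule $C$, we clearly have
\begin{equation}\label{sup}
\nu(C)\leq\sup\{d(\omega,C)\mid\omega\text{ periodic}\}.
\end{equation}

\begin{lem}\label{agree}
Let $\ell\in\mathcal L$ factor through distinct $\pi,\tilde\pi\in\Pi$. Let $F$ and $\tilde F$ be periodic functions on $Q$ factoring through $\pi$ and $\tilde\pi$, respectively. If $F=\tilde F$ outside a set of density $\varepsilon$, then $F$ agrees with a periodic function of $\ell$ outside a set of density at most $\varepsilon$.
\end{lem}

\begin{proof}
Extend generators of $\ker\pi$ and $\ker\tilde\pi$ to a basis of $Q$. In the resulting coordinates $(s,t,u)$ we have $u=\pm\ell$, $F=F(t,u)$ and $\tilde F=\tilde F(s,u)$. Fix a value of $s$ for which the disagreement has density at most $\varepsilon$, and take $\tilde F(s,\cdot)$.
\end{proof}

\subsection{From colorings to subgroups}

Set $N=\bigoplus_XA$. Choose a subgroup $A_1<A$ of prime index and an element $\alpha\in A\setminus A_1$, and set $A_0=A$. For $\gamma\in X$, let $\alpha_\gamma\in N$ be the copy of $\alpha$ at $\gamma$. Define continuous maps between $\{0,1\}^X$ and $\Sub(G)$ by
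\[
\sub(\omega)=\bigoplus_{\gamma\in X}A_{\omega(\gamma)},\qquad
\col(H)(\gamma)=\begin{cases}0&\text{if }\alpha_\gamma\in H,\\1&\text{otherwise.}\end{cases}
\]
Then $\col\circ\sub$ is the identity. Conjugation by $N$ fixes $\sub(\omega)$ and does not change $\col(H)$. Under both maps, conjugation by $n\in Q$ corresponds to the shift by $-n$. In particular, $\sub_*\nu$ is an IRS for every invariant probability measure $\nu$.

\begin{prop}\label{transfer}
\leavevmode
\begin{enumerate}
\item If $\mu$ is a co-sofic IRS, then $\col_*\mu\in\Per(\{0,1\})$.
\item Every periodic measure on $\{0,1\}^X$ equals $\col_*\mu$ for some finite index IRS $\mu$.
\item If $\nu\in\Per(\{0,1\})$, then $\sub_*\nu$ is co-sofic.
\end{enumerate}
\end{prop}

\begin{proof}
The map $\col$ sends the uniform measure on a finite conjugacy class to the uniform measure on a finite orbit. Every finite index IRS is a countable convex combination of measures of the former kind. This gives (i).

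Let $\nu$ be a periodic measure, and let $r\geq1$ be such that $rQ$ fixes its support pointwise. For $\omega$ in the support, let $N_r(\omega)$ be the kernel of the map
\[
N\longrightarrow\bigoplus_{\gamma\in X/rQ}A/A_{\omega(\gamma)}
\]
that sums the coordinates over each $rQ$-orbit. The subgroup $K_r(\omega)=rQ\ltimes N_r(\omega)$ has finite index in $G$. It is normalized by $N$, because $[N,rQ]\leq N_r(\omega)$. Conjugation by $n\in Q$ takes it to $K_r((-n)\omega)$. Hence $(K_r)_*\nu$ is a finite index IRS. Since $\col(K_r(\omega))=\omega$, we obtain (ii).

Any finite subset of $X$ injects into $X/rQ$ for large $r$. Thus $K_r(\omega)\to\sub(\omega)$ as $r\to\infty$, and $\sub_*\nu$ is co-sofic. Passing to limits gives (iii).
\end{proof}

\section{Almost additive functions}\label{adds}

Let $\T=\R/\Z$, and let $\|t\|$ be the distance from $t$ to $\Z$. With $\mathrm e(t)=\exp(2\pi\sqrt{-1}\,t)$, we have $4\|t\|\leq|\mathrm e(t)-1|\leq7\|t\|$.

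\begin{lem}\label{exact}
\leavevmode
\begin{enumerate}
\item If $\|ht\|\leq1/10$ for $h=1,\dots,L$, then $\|t\|\leq1/(10L)$.
\item If $\lambda\in\Q\setminus\Z$, then $\E_a\|\lambda a+\rho\|\geq1/7$ for every $\rho$.
\end{enumerate}
\end{lem}

\begin{proof}
If $h\|t\|\leq 1/10$, then $(h+1)\|t\|\leq1/5$, and so $\|(h+1)t\|=(h+1)\|t\|$. Thus (i) follows by induction. For (ii), note that $\E_a\,\mathrm e(\lambda a+\rho)=0$.
\end{proof}

\begin{lem}\label{blr}
Let $f,f',f''$ be periodic functions from $\Z$ to an abelian group $B$.
\begin{enumerate}
\item Suppose that $f(a)+f'(b)=f''(a+b)$ outside a set of density $\varepsilon<1/6$. Then there is $\beta\in B$ of finite order such that $f(a)-a\beta$ and $f'(b)-b\beta$ are each constant outside a set of density at most $4\varepsilon$.
\item Suppose that $B=\T$ and $\E\|f(a)+f'(b)-f''(a+b)\|\leq\varepsilon$, where $\varepsilon>0$. Then there are $\xi,p,q\in\Q$ such that $\E\|f(a)-\xi a-p\|$ and $\E\|f'(b)-\xi b-q\|$ are at most $2\sqrt\varepsilon$.
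\end{enumerate}
\end{lem}

\begin{proof}
(i) Fix $h$, and use the hypothesis at $(a+h,b)$ and at $(a,b+h)$. We get $f(a+h)-f(a)=f'(b+h)-f'(b)$ outside density $2\varepsilon$. Fixing a suitable $b$, we find $\beta_h\in B$ which equals the left side outside density $2\varepsilon$. It then equals the right side outside density $4\varepsilon$. Since $6\varepsilon<1$, we have $\beta_{h+h'}=\beta_h+\beta_{h'}$. Thus $\beta_h=h\beta$, and $\beta$ has finite order by periodicity. Now average over $h$ and fix a suitable $a$, respectively $b$.

(ii) We may assume $\varepsilon<1/7$. Let $F,F',F''$ be the compositions of $f,f',f''$ with $\mathrm e$, and take Fourier transforms modulo a common period. By the Cauchy--Schwarz inequality and Parseval's identity,
\[
(1-7\varepsilon)^2\leq\Big|\sum_\xi\widehat F(\xi)\widehat{F'}(\xi)\overline{\widehat{F''}(\xi)}\Big|^2\leq\sum_\xi|\widehat F(\xi)\widehat{F'}(\xi)|^2\leq\max_\xi|\widehat F(\xi)\widehat{F'}(\xi)|.
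\]
So $|\widehat F(\xi)|$ and $|\widehat{F'}(\xi)|$ are at least $1-14\varepsilon$ for some rational $\xi$. If $\mathrm e(p)$ is the phase of $\widehat F(\xi)$, then $\E|F(a)-\mathrm e(\xi a+p)|^2\leq28\varepsilon$. Hence $\E\|f(a)-\xi a-p\|\leq\sqrt{28\varepsilon}/4<2\sqrt\varepsilon$. The strict inequality lets us take $p$ rational. The same argument applies to $f'$.
\end{proof}

For a function $F$ on $Q$, set $\partial_aF(n)=F(n+(1,0,0))-F(n)$ and $\partial_bF(n)=F(n+(0,1,0))-F(n)$. The next proposition is what makes multiplication exact.

\begin{prop}\label{flux}
There is an absolute constant $\varepsilon_0>0$ with the following property. For $\pi\in\Pi$, let $w^\pi:Q\to\T$ be a periodic function factoring through $\pi$, and let $\lambda,\rho\in\Q$. Suppose that $\E\|F\|\leq\varepsilon_0$ for each of the three functions
\[
F=w^{a,b}+w^{a+b,c}-w^{b,c}-w^{a,b+c},\qquad F=\partial_aw^{a,b},\qquad F=\partial_bw^{a,b}-\lambda a-\rho.
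\]
Then $\lambda\in\Z$.
\end{prop}

\begin{proof}
Write $F\approx F'$ if $\E\|F-F'\|=O(\varepsilon_0)$. All implied constants are absolute. In particular they do not depend on the integers $h,h',k,l$ below.

Regard $w=w^{a,b}$ as a function on $\Z^2$. Let $u_h$ and $v_h$ be the difference operators with steps $(h,0)$ and $(0,h)$. Apply to the first function $F$ the differences with steps $h(1,0,0)$, $k(0,1,-1)$ and $l(1,-1,0)$. These annihilate $w^{b,c}$, $w^{a,b+c}$ and $w^{a+b,c}$, respectively. On $w$ they act as $u_h$, $v_k$ and a translate of $u_l-v_l$. Therefore
\begin{equation}\label{third}
u_hu_lv_kw\approx u_hv_lv_kw\qquad\text{for all }h,k,l.
\end{equation}
The left side is symmetric in $h,l$, and the right side is symmetric in $l,k$. Hence, up to $\approx$, both sides are invariant under all permutations of $h,k,l$.

Set $D_{h,k}=u_hv_kw-u_kv_hw$. By this symmetry, $u_lD_{h,k}\approx0$ and $v_lD_{h,k}\approx0$ for every $l$. So $D_{h,k}$ is $\approx$ each of its translates. Averaging over the translates, we find a constant $\beta(h,k)\in\T$ with $D_{h,k}\approx\beta(h,k)$.

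We have $u_{h+h'}=u_h+u_{h'}+u_hu_{h'}$, and likewise for $v$. Together with \eqref{third} and the symmetry, this gives
\[
D_{h+h',k}-D_{h,k}-D_{h',k}=u_hu_{h'}v_kw-u_kv_hv_{h'}w\approx0.
\]
Moreover $D_{k,h}=-D_{h,k}$ and $D_{h,h}=0$. The other two hypotheses give $D_{h,1}=u_hv_1w-v_hu_1w\approx\lambda h$. Thus there is $\varepsilon=O(\varepsilon_0)$ such that $\beta$ is additive in each variable up to an error of norm at most $\varepsilon$, and
\[
\|\beta(h,h)\|\leq\varepsilon,\qquad\|\beta(h,1)-\lambda h\|\leq\varepsilon\qquad\text{for all }h.
\]
Choose $\varepsilon_0$ so that $\varepsilon\leq1/60$.

Set $\psi_k(h)=\beta(h,k)-\lambda hk$ and $s_k=\sup_h\|\psi_k(h)\|$. We claim that $s_k\leq\varepsilon$ for all $k\geq1$. This holds for $k=1$. If it holds for $k$, then additivity in the second variable gives $s_{k+1}\leq3\varepsilon<1/4$. Additivity in the first variable then gives
\[
2\|\psi_{k+1}(h)\|=\|2\psi_{k+1}(h)\|\leq\|\psi_{k+1}(2h)\|+\varepsilon\leq s_{k+1}+\varepsilon.
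\]
Taking the supremum, we get $s_{k+1}\leq\varepsilon$, as claimed.

Taking $k=h$ shows that $\|\lambda h^2\|\leq2\varepsilon$ for all $h\geq1$. Since $2h=(h+1)^2-h^2-1$, we get $\|2\lambda h\|\leq6\varepsilon$. So $2\lambda\in\Z$ by Lemma \ref{exact} (i). As $\|\lambda\|\leq2\varepsilon$, we conclude that $\lambda\in\Z$.
\end{proof}

\section{The rule attached to a system of equations}\label{rules}

Let $M\geq100$ be an integer and set $\eta=1/M$. The value of $M$ will be fixed once and for all in Proposition \ref{sound}. Set $D=\{0,\eta,\dots,1-\eta\}\subset\R$. For $t\in\R$, let $\{t\}$ be its fractional part, let $\rd(t)$ be the largest element of $D$ not exceeding $\{t\}$, and let $\langle t\rangle=\lfloor t+1/2\rfloor$.

\begin{dfn}
An \textit{elementary system} $S$ in the variables $x_1,\dots,x_m$ consists of the equation $x_1=1/4$ and finitely many equations of the forms $x_i+x_j=x_k$ and $x_ix_j=x_k$. The indices need not be distinct. A real solution is \textit{small} if $|x_i|\leq1/4$ for all $i$, and $|x_j|\leq\eta$ for every equation $x_ix_j=x_k$ of $S$.
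\end{dfn}

\subsection{Construction of the rule}

Fix an elementary system $S$. We consider colorings made up of the following functions $Q\to D$.
\begin{itemize}
\item For each $i$ and each $\ell\in\mathcal L$, two functions $f_i^\ell$ and $\tilde f_i^\ell$. They factor, respectively, through the two members of $\Pi$ through which $\ell$ factors.
\item For each linear equation $e$ of $S$, a function $g_e$ factoring through $(b,c)$.
\item For each product equation $e$ of $S$ and each $\pi\in\Pi$, a function $z_e^\pi$ factoring through $\pi$.
\end{itemize}
Group these functions according to $\pi$, and pad the four groups with zeros to a common length. This gives a coloring with values in a finite power $\Sigma$ of $D$.

Write $t\doteq t'$ if $\|t-t'\|\leq10\eta$. Let $C_S\subset\Sigma^X$ be the set of colorings for which the following hold at the point $n=0$.
\begin{enumerate}[label=(R\arabic*)]
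\item For all $i$ and $\ell$: $f_i^\ell=\tilde f_i^\ell$.
\item For all $i$: $f_i^a+f_i^b\doteq f_i^{a+b}$, $\ f_i^b+f_i^c\doteq f_i^{b+c}$, and $\|\partial_af_i^a\|\leq1/4+\eta$.
\item For the equation $e$ given by $x_1=1/4$: $\partial_af_1^a\doteq1/4$ and $4f_1^a\doteq g_e$.
\item For each equation $e$ of the form $x_i+x_j=x_k$: $f_i^a+f_j^a-f_k^a\doteq g_e$.
\item For each equation $e$ of the form $x_ix_j=x_k$: $\partial_af_j^a\doteq0$, and
\begin{align}
z_e^{a,b}+z_e^{a+b,c}-z_e^{b,c}-z_e^{a,b+c}&\doteq\langle f_i^a+f_i^b-f_i^{a+b}\rangle\,f_j^c,\label{r1}\\
\partial_az_e^{a,b}&\doteq\langle-\partial_af_i^a\rangle\,f_j^b,\label{r2}\\
\partial_bz_e^{a,b}&\doteq f_k^a.\label{r3}
\end{align}
\end{enumerate}
The set $C_S$ is a rule, and it can be computed from $S$.

\subsection{Construction of the invariant measures}

Let $x=(x_1,\dots,x_m)$ be a real solution of $S$. Choose $\theta_1,\dots,\theta_m\in\R^3$. For each product equation $e$, choose $\tau_e\in\T^{3\times3}$, regarded as a bi-additive function $\tau_e(\ell,\ell')$ of two integer linear forms. For $u,v\in\R^3$, let $u\otimes v$ be the function $(\ell,\ell')\mapsto\ell(u)\ell'(v)$. Set
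\[
\phi_i^\ell(n)=\ell(x_in+\theta_i)\in\R.
\]
If $e$ is the equation $x_ix_j=x_k$ and $(\ell,\ell')\in\Pi$, set
\begin{equation}\label{bracket}
Z_e^{\ell,\ell'}(n)=\lfloor\phi_i^\ell(n)\rfloor\,\phi_j^{\ell'}(n)+\ell(\theta_k-x_j\theta_i)\,\ell'(n)+\tau_e(\ell,\ell')\in\T.
\end{equation}
Define the coloring $\omega_x(\theta,\tau)$ by $f_i^\ell=\tilde f_i^\ell=\rd(\phi_i^\ell)$ and $z_e^\pi=\rd(Z_e^\pi)$. The function $g_e$ is the constant $\rd(4a(\theta_1))$ for the equation $x_1=1/4$, and the constant $\rd(a(\theta_i+\theta_j-\theta_k))$ for $x_i+x_j=x_k$.

\begin{lem}\label{complete}
If $x$ is small, then $\omega_x(\theta,\tau)\in C_S$ for all $\theta$ and $\tau$.
\end{lem}

\begin{proof}
Each rounding changes a value by less than $\eta$. So (R1)--(R4) and the first condition of (R5) are immediate.

The last two terms of \eqref{bracket} are bi-additive in $(\ell,\ell')$. They therefore cancel in the alternating sum
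\[
Z_e^{a,b}+Z_e^{a+b,c}-Z_e^{b,c}-Z_e^{a,b+c}=\big(\lfloor\phi_i^{a+b}\rfloor-\lfloor\phi_i^a\rfloor-\lfloor\phi_i^b\rfloor\big)\phi_j^c.
\]
The integer in parentheses is $\{\phi_i^a\}+\{\phi_i^b\}-\{\phi_i^{a+b}\}\in\{0,1\}$, so it equals $\langle f_i^a+f_i^b-f_i^{a+b}\rangle$. This gives \eqref{r1}.

Next, $\partial_aZ_e^{a,b}=(\partial_a\lfloor\phi_i^a\rfloor)\phi_j^b$. The integer $\partial_a\lfloor\phi_i^a\rfloor=x_i-\partial_a\{\phi_i^a\}$ lies in $\{0,\pm1\}$. It equals $\langle-\partial_af_i^a\rangle$ because $|x_i|\leq1/4$. This gives \eqref{r2}.

Finally, since $x_ix_j=x_k$,
\[
\partial_bZ_e^{a,b}=x_j\lfloor\phi_i^a\rfloor+a(\theta_k-x_j\theta_i)=\phi_k^a-x_j\{\phi_i^a\}.
\]
As $|x_j|\leq\eta$, we obtain \eqref{r3}.
\end{proof}

Let $\nu_x$ be the law of $\omega_x(\theta,\tau)$ when $\theta$ is uniform in $[0,1)^{3m}$ and the $\tau_e$ are uniform, all independently. If $x$ is rational and $Lx\in\Z^m$, define $\nu_{x,L}$ in the same way, but with the entries of $\theta$ uniform in $L^{-1}\Z\cap[0,1)$ and those of $\tau_e$ uniform in $L^{-2}\Z/\Z$.

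\begin{lem}\label{measures}
The measure $\nu_x$ is invariant and depends continuously on $x$. If $x$ is rational, then the $\nu_{x,L}$ are periodic measures converging to $\nu_x$ as $L\to\infty$.
\end{lem}

\begin{proof}
Let $n_0\in Q$ and set $\theta_i'=\theta_i+x_in_0$. The equations of $S$ show that replacing $\theta$ by $\theta'$ does not change the constants $g_e$. For a product equation $x_ix_j=x_k$ it does not change $\theta_k-x_j\theta_i$ either. Hence
\[
n_0\,\omega_x(\theta,\tau)=\omega_x(\theta',\tau'),\qquad\tau_e'=\tau_e+(\theta_k-x_j\theta_i)\otimes n_0.
\]
For $u\in(\Z^3)^m$, expanding \eqref{bracket} modulo $1$ gives
\[
\omega_x(\theta+u,\tau)=\omega_x(\theta,\tau''),\qquad\tau_e''=\tau_e+u_i\otimes\theta_j.
\]
Thus, for uniform $\tau$, the law of $\omega_x(\theta,\tau)$ depends only on $\theta$ modulo $1$, and the shift by $n_0$ acts on this parameter by a translation. So $\nu_x$ is invariant. The same formulas preserve the grids that define $\nu_{x,L}$. Hence $\nu_{x,L}$ is invariant, and it is finitely supported.

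The color of a given line is locally constant in $(x,\theta,\tau)$ unless one of finitely many rounded quantities is a multiple of $\eta$. For fixed $x$ this happens only on a null set of $(\theta,\tau)$. Indeed, $\phi_i^\ell(n)$ and the arguments of the $g_e$ are non-constant affine functions of $\theta$, and $Z_e^\pi(n)$ is uniform in $\T$ for each fixed $\theta$. Continuity now follows from dominated convergence, and $\nu_{x,L}\to\nu_x$ from the convergence of Riemann sums.
\end{proof}

\subsection{Periodic colorings obeying the rule}

\begin{prop}\label{sound}
There is a choice of $M$, independent of $S$, for which the following holds. Let $\omega$ be a periodic coloring with $d(\omega,C_S)\geq1-\eta$. Then $S$ has a rational solution $\xi$ such that $|\xi_i|<1/3$ and
\begin{equation}\label{freq}
\E_n\|f_i^a(n+(h,0,0))-f_i^a(n)-h\xi_i\|\leq1/20
\end{equation}
for all $i$ and all $h\in\Z$.
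\end{prop}

\begin{proof}
Write $F\approx F'$ if $\E\|F-F'\|=O(\sqrt\eta)$. We treat one variable or one equation at a time, so all implied constants are absolute. We take $M$ large in terms of these constants.

By (R1) and Lemma \ref{agree}, we can change each $f_i^\ell$ on a set of density at most $\eta$ so that it becomes a periodic function of $\ell$. Each single condition in (R2)--(R5) involves a bounded number of values. So it still holds outside a set of density $O(\eta)$.

\textit{The frequencies.} Apply Lemma \ref{blr} (ii) to the first two conditions of (R2). The two resulting frequencies of $f_i^b$ agree modulo $1$ by Lemma \ref{exact} (ii). We obtain $\xi_i\in\Q\cap[-1/2,1/2]$ and $\theta_i\in\Q^3$ such that
\begin{equation}\label{affine}
f_i^\ell\approx\phi_i^\ell,\qquad\text{where }\phi_i^\ell(n)=\ell(\xi_in+\theta_i)\in\Q.
\end{equation}
This holds for $\ell=a,b,c$, and then by (R2) for all $\ell\in\mathcal L$. It implies \eqref{freq}, also for the original $f_i^a$. The last condition of (R2) gives $|\xi_i|\leq1/4+O(\sqrt\eta)<1/3$.

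\textit{The linear equations.} The functions $g_e$ do not depend on $a$. So (R4), \eqref{affine} and Lemma \ref{exact} (ii) give $\xi_i+\xi_j-\xi_k\in\Z$. This integer has absolute value less than $1$, so it vanishes. In the same way (R3) gives $4\xi_1\in\Z$ and $\xi_1=1/4+O(\sqrt\eta)$. Hence $\xi_1=1/4$.

\textit{The product equations.} Let $e$ be the equation $x_ix_j=x_k$. The first condition of (R5) gives $|\xi_j|=O(\sqrt\eta)$. For $\ell\in\{a,b,a+b\}$, set
\[
I^\ell=\langle\phi_i^\ell-f_i^\ell\rangle,\qquad r^\ell=\phi_i^\ell-f_i^\ell-I^\ell.
\]
Both are functions of $\ell$. The function $r^\ell$ is periodic, with $|r^\ell|\leq1/2$ and $\E|r^\ell|=O(\sqrt\eta)$. The integer-valued function $I^\ell$ is periodic modulo every positive integer. The values of $\phi_j^{\ell'}$ have a common denominator. Hence, for $(\ell,\ell')\in\Pi$,
\[
w^{\ell,\ell'}=z_e^{\ell,\ell'}-I^\ell\phi_j^{\ell'}
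\]
is a periodic function $Q\to\T$ factoring through $(\ell,\ell')$. We check the three hypotheses of Proposition \ref{flux}.

First, we have the identities
\begin{align*}
I^a\phi_j^b+I^{a+b}\phi_j^c-I^b\phi_j^c-I^a\phi_j^{b+c}&=(I^{a+b}-I^a-I^b)\phi_j^c,\\
f_i^a+f_i^b-f_i^{a+b}&=(I^{a+b}-I^a-I^b)+(r^{a+b}-r^a-r^b).
\end{align*}
By Markov's inequality, the bounded integer $\langle f_i^a+f_i^b-f_i^{a+b}\rangle$ equals $I^{a+b}-I^a-I^b$ outside a set of density $O(\sqrt\eta)$. Thus \eqref{r1} and \eqref{affine} give
\[
w^{a,b}+w^{a+b,c}-w^{b,c}-w^{a,b+c}\approx0.
\]

Second, $-\partial_af_i^a=\partial_aI^a-\xi_i+\partial_ar^a$ and $|\xi_i|<1/3$. So the bounded integer $\langle-\partial_af_i^a\rangle$ equals $\partial_aI^a$ outside a set of density $O(\sqrt\eta)$. Thus \eqref{r2} gives $\partial_aw^{a,b}\approx0$.

Third, $\partial_b(I^a\phi_j^b)=\xi_j(\phi_i^a-f_i^a-r^a)\approx\xi_j\phi_i^a$, because $|\xi_j|=O(\sqrt\eta)$. Thus \eqref{r3} gives
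\[
\partial_bw^{a,b}\approx\phi_k^a-\xi_j\phi_i^a=(\xi_k-\xi_i\xi_j)a+\rho
\]
for a constant $\rho\in\Q$.

Proposition \ref{flux} now yields $\xi_k-\xi_i\xi_j\in\Z$. Its absolute value is less than $1$, so $\xi_k=\xi_i\xi_j$.
\end{proof}

We fix this $M$ for the rest of the paper.

\begin{cor}\label{equiv}
The map $x\mapsto\nu_x$ is injective on small solutions. For a small solution $x$, the following are equivalent.
\begin{enumerate}
\item $x$ is a limit of rational solutions of $S$.
\item $\nu_x\in\Per(\Sigma)$.
\item For every rule $C$ with $\nu_x(C)=1$, some periodic $\omega$ has $d(\omega,C)\geq1-\eta$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $C_{x,L}$ be the set of colorings in $C_S$ such that
\[
\|f_i^a(h,0,0)-f_i^a(0)-hx_i\|\leq\eta\qquad\text{for all }i\text{ and }1\leq h\leq L.
\]
This is a rule, and $\nu_x(C_{x,L})=1$ by construction and Lemma \ref{complete}. If $\nu_x=\nu_{x'}$, it follows that $\|h(x_i-x_i')\|\leq2\eta$ for all $h\geq1$. Hence $x=x'$ by Lemma \ref{exact} (i).

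Lemma \ref{measures} shows that (i) implies (ii), and \eqref{sup} shows that (ii) implies (iii). Assume (iii), and apply it to $C_{x,L}$. Proposition \ref{sound} gives a rational solution $\xi$ with $\|h(\xi_i-x_i)\|\leq1/20+2\eta\leq1/10$ for $1\leq h\leq L$. Since $|\xi_i-x_i|<7/12$, Lemma \ref{exact} (i) gives $|\xi_i-x_i|\leq1/(10L)$. As $L$ is arbitrary, (i) holds.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{univ}}\label{proofs}

\subsection{Reduction to two colors}

The alphabet $\Sigma$ grows with $S$, while the group $G$ must stay fixed. We therefore recode with two colors, at a cost that does not depend on $\Sigma$.

\begin{prop}\label{binary}
There is an absolute constant $\kappa\geq1$ with the following property. For every finite set $\Sigma$ there are a continuous map $\nu\mapsto\nu'$ from the invariant probability measures on $\Sigma^X$ to those on $\{0,1\}^X$, and a computable map $C\mapsto C'$ between the corresponding rules, such that:
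\begin{enumerate}
\item $\nu'(C')=\nu(C)$, and $\nu'$ is periodic if $\nu$ is.
\item If some periodic $\omega'$ has $d(\omega',C')\geq1-\varepsilon$, then some periodic $\omega$ has $d(\omega,C)\geq1-\kappa\varepsilon$.
\end{enumerate}
In particular, $\nu\mapsto\nu'$ is injective.
\end{prop}

\begin{proof}
Identify $\Sigma$ with $\{3,\dots,L-2\}$, and set $B=\{0,\dots,L-1\}$. In this proof we view each $\omega^\pi$ as a function on $\Z^2$.

Let $\enc(\omega)^\pi$ take the value $1$ exactly at the points $Lp$, $Lp+(1,0)$ and $Lp+(\omega^\pi(p),0)$, for $p\in\Z^2$. For a binary coloring $\omega'$, let $\dec(\omega')^\pi(p)$ be the least $\sigma\in\Sigma$ with $\omega'^\pi(Lp+(\sigma,0))=1$, or $3$ if there is none. Then $\dec\circ\enc$ is the identity. Both maps intertwine the shift by $n$ on $\Sigma^X$ with the shift by $Ln$ on $\{0,1\}^X$. Hence
\[
\nu'=L^{-3}\sum_{t\in B^3}t_*\enc_*\nu
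\]
is invariant.

Call $p$ a \textit{marker} of $\omega'^\pi$ if $\omega'^\pi(p)=\omega'^\pi(p+(1,0))=1$. Let $o^\pi(p)\in(\Z/L\Z)^2$ be the class of the lexicographically first $r\in B^2$ such that $p-r$ is a marker, or $0$ if there is none. Let $C'$ consist of those $\omega'$ for which some $t\in B^3$ satisfies
\begin{gather*}
o^\pi(\pi(n))\equiv\pi(t+n)\pmod L\quad\text{for all }\pi\in\Pi\text{ and }n\in\{0,(1,0,0)\},\\
\dec((-t)\omega')\in C.
\end{gather*}
The congruences determine $t$. The markers of $\enc(\omega)^\pi$ are exactly the points of $L\Z^2$. So $t\enc(\omega)\in C'$ if and only if $\omega\in C$. This proves (i).

For (ii) we may assume that $\varepsilon$ is small, by enlarging $\kappa$. When $n\omega'\in C'$, let $t(n)$ be the corresponding element of $B^3$. For $\ell\in\mathcal L$, the residue $\ell(t(n))$ can be read from $o^\pi(\pi(n))$ for either of the two maps $\pi$ through which $\ell$ factors. Lemma \ref{agree} gives periodic functions $s^\ell:\Z\to\Z/L\Z$ such that, outside a set of density $O(\varepsilon)$,
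\begin{gather*}
s^\ell(\ell(n))\equiv\ell(t(n)),\qquad s^a(a+1)=s^a(a)+1,\\
s^a(a)+s^b(b)=s^{a+b}(a+b),\qquad s^b(b)+s^c(c)=s^{b+c}(b+c).
\end{gather*}
Apply Lemma \ref{blr} (i) to the last two identities. The two slopes $\beta$ agree, since both are the typical increment of $s^b$. They equal $1$, the typical increment of $s^a$. Hence there is $n_0\in Q$ such that $n\omega'\in C'$ and $t(n)\equiv n-n_0\pmod L$ outside a set of density $O(\varepsilon)$.

For such $n$ we have $n-t(n)=n_0+Ln'$, where $n'=\lfloor(n-n_0)/L\rfloor$ coordinatewise. So $n'\dec(n_0\omega')\in C$. The map $n\mapsto n'$ preserves densities. Therefore the periodic coloring $\omega=\dec(n_0\omega')$ satisfies $d(\omega,C)\geq1-O(\varepsilon)$.
\end{proof}

\subsection{Reduction to elementary systems}

\begin{lem}\label{elem}
Let $V\subset\mathbb A^s$ be given by polynomials with integer coefficients, and assume $V(\R)\subset[-1,1]^s$. One can compute an elementary system $S$ with the following property. There is a homeomorphism $t\mapsto x(t)$ from $V(\R)$ onto the set of real solutions of $S$, it maps $V(\Q)$ onto the set of rational solutions, and every $x(t)$ is small.
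\end{lem}

\begin{proof}
Start with $x_1=1/4$ and $x_{i+1}+x_{i+1}=x_i$ for $1\leq i<R$, and set $y_0=x_R=2^{-R-1}$. Add variables $y_1,\dots,y_s$, and a variable $o$ with the equation $o+o=o$.

Homogenize each defining polynomial to a form of positive degree in $y_0,\dots,y_s$. Write this form as a difference of two non-zero forms with non-negative integer coefficients. Build both from $y_0,\dots,y_s$ by additions and multiplications, introducing one variable and one equation at each step. If $x_p$ and $x_q$ are the two results, add the equation $x_p+o=x_q$.

The solutions of this system correspond to the points $t=(y_1,\dots,y_s)/y_0$ of $V$, by polynomial maps over $\Q$ in both directions. Every variable introduced in the building steps is a polynomial in $y_0,\dots,y_s$ that has no constant term and does not depend on $R$. Since $|y_i|\leq y_0$, we can compute $R$ so that these variables and the $y_i$ all have absolute value at most $\eta$ on $V(\R)$. Only these variables occur in product equations, so every $x(t)$ is small.
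\end{proof}

The next lemma is a variant of an argument of R. Robinson; see \cite[Section II.7]{S91}.

\begin{lem}\label{compact}
From a non-constant $P\in\Z[t_1,\dots,t_s]$ one can compute a variety $V$ as in Lemma \ref{elem} such that $V(\R)\neq\emptyset$, and $V(\Q)\neq\emptyset$ if and only if $P$ has a rational zero.
\end{lem}

\begin{proof}
Let $P^h$ be the homogenization of $P$. Define $V$ by
\[
P^h(y_0,\dots,y_s)=0,\qquad y_0^2+2v^2=1,\qquad\sum_{i=1}^sy_i^2+\sum_{j=1}^4w_j^2=v^2.
\]
All real solutions lie in the unit cube. One of them has $v=w_1=1/\sqrt2$ and all other coordinates zero. A rational solution has $y_0\neq0$ because $\sqrt2$ is irrational, so it gives a rational zero of $P$.

Conversely, let $t$ be a rational zero of $P$. Choose positive integers $p,q$ with $p^2-2q^2=1$ and $q^2\geq\sum t_i^2$. Set $y_0=1/p$, $v=q/p$ and $y_i=t_i/p$. Lagrange's four-square theorem provides rational $w_j$.
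\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
Given $P$, compute $V$ by Lemma \ref{compact} and then $S$ by Lemma \ref{elem}. Set
\[
T_P=\col^{-1}(C_S'),\qquad\delta=\eta/\kappa.
\]

(i) Take $t\in V(\R)$. By Lemma \ref{complete} and Proposition \ref{binary} (i), the IRS $\sub_*(\nu_{x(t)}')$ gives measure $1$ to $T_P$.

(ii) Take $t\in V(\Q)$. For suitable $L$, the measure $\nu_{x(t),L}'$ is periodic and gives measure $1$ to $C_S'$. Now apply Proposition \ref{transfer} (ii).

(iii) Suppose $\val(T_P)>1-\delta$. By Proposition \ref{transfer} (i) and \eqref{sup}, some periodic $\omega'$ has $d(\omega',C_S')>1-\delta$. By Proposition \ref{binary} (ii), some periodic $\omega$ has $d(\omega,C_S)\geq1-\eta$. By Proposition \ref{sound}, $S$ has a rational solution. Hence $P$ has a rational zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{undec}]
The first assertion follows from Theorem \ref{main} and \cite{O26}. For the second, choose $r$ with $(1-\delta)^r\leq\varepsilon$. Let $G_1,\dots,G_r$ be the factors of $G^r$, and consider the test
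\[
\{H\leq G^r\mid H\cap G_j\in T_P\text{ for all }j\}.
\]
If $P$ has a rational zero, a product of finite index IRSs passes this test with probability $1$. Suppose that $P$ has none, and let $K\leq G^r$ have finite index. Conjugating $K$ by a uniformly random element of a suitable finite quotient $\overline G^{\,r}$ conjugates the subgroups $K\cap G_j$ independently. So the $r$ conditions are independent, and each has probability at most $1-\delta$. The sofic value is thus at most $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{univ}]
After rescaling, we may apply Lemma \ref{elem} to $V$. We first show that
\begin{equation}\label{key}
\nu_{x(t)}'\in\Per(\{0,1\})\iff t\in\overline{V(\Q)}.
\end{equation}
If $t\in\overline{V(\Q)}$, then $\nu_{x(t)}\in\Per(\Sigma)$ by Corollary \ref{equiv}. The left side follows from Proposition \ref{binary} (i) and continuity. Conversely, assume the left side, and let $C$ be a rule with $\nu_{x(t)}(C)=1$. Then $\nu_{x(t)}'(C')=1$. By \eqref{sup} and Proposition \ref{binary} (ii), some periodic $\omega$ has $d(\omega,C)\geq1-\eta$. Corollary \ref{equiv} gives $t\in\overline{V(\Q)}$.

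Now set $\mu_t=\sub_*(\nu_{x(t)}')$. This is a composition of continuous injections. By Proposition \ref{transfer} (i) and (iii), $\mu_t$ is co-sofic if and only if $\nu_{x(t)}'\in\Per(\{0,1\})$. So the theorem follows from \eqref{key}.
\end{proof}

\section{Finite-dimensional representations}\label{units}

Let $A=\Z/2\Z$, and identify $\{0,1\}^X$ with the dual group of $N$. The indicator function of a rule $C$ is then the Fourier transform of a computable projection $p_C\in\Q[N]$. For an invariant probability measure $\nu$, let $\varphi_\nu$ be equal to the Fourier transform of $\nu$ on $N$ and to $0$ outside $N$. This is a trace on $G$, and $\nu\mapsto\varphi_\nu$ is a continuous injection. The following dictionary is standard; compare \cite{LV24}.

\begin{lem}\label{dict}
\leavevmode
\begin{enumerate}
\item For every finite-dimensional unitary representation $\rho$ of $G$, there is a periodic measure $\nu_\rho$ with $\tr\circ\rho=\varphi_{\nu_\rho}$ on $N$. The uniform measure on any finite orbit arises in this way.
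\item The trace $\varphi_\nu$ is a pointwise limit of traces $\tr\circ\rho$ if and only if $\nu\in\Per(\{0,1\})$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\nu_\rho$ be the distribution of the characters occurring in $\rho|_N$, counted with multiplicity. It is finitely supported and invariant. Given a finite orbit $O$, let $N$ act diagonally on $\ell^2(O)$ and let $Q$ permute the basis.

(ii) Necessity follows from (i) by restriction to $N$. For sufficiency, it is enough to treat a periodic $\nu$ with rational weights. Taking direct sums, we have $\nu=\nu_\rho$ for some $\rho$. The normalized traces of the tensor products of $\rho$ with the regular representations of $Q/rQ$ converge to $\varphi_\nu$ as $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unitary}]
(i) Let $S$ be as in the proof of Theorem \ref{main}, and set $p=p_{C_S'}$. Then $\tr\rho(p)=\nu_\rho(C_S')$. If $P$ has a rational zero, that proof gives a finite orbit contained in $C_S'$. The corresponding representation satisfies $\rho(p)=1$. Otherwise the same proof gives $d(\omega',C_S')\leq1-\delta$ for every periodic $\omega'$. Hence $\tr\rho(p)\leq1-\delta$.

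(ii) Set $\varphi_t=\varphi_\nu$ with $\nu=\nu_{x(t)}'$, and combine Lemma \ref{dict} (ii) with \eqref{key}.
\end{proof}

\end{document}
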